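\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\WF}{\mathrm{WF}_a}
\newcommand{\im}{\operatorname{Im}}

\title{Non linear eigenvalues and the instability\\ of analytic hypoellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We exhibit a sum of squares $P$ of real polynomial vector fields on $\R^7$, satisfying H\"ormander's condition at step two, which is analytic hypoelliptic while $P+\alpha x_1$ is not, for any real $\alpha\neq0$. The property is also lost if one of the fields is multiplied by a constant, or if two of them are rotated. Thus the analytic hypoellipticity of a sum of squares is determined neither by its principal symbol nor by the module generated by its vector fields. The singular solutions come from a non linear eigenvalue, which we obtain from the Krein--Rutman Theorem.
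\end{abstract}

\section{Introduction}

An operator $P$ is analytic hypoelliptic if every distribution $u$ is real analytic on each open set where $Pu$ is. Sums of squares of analytic vector fields satisfying the bracket condition are $C^\infty$ hypoelliptic \cite{Ho1}, but Baouendi and Goulaouic \cite{BG} found that they need not be analytic hypoelliptic. Ever since, the goal has been to tell the two cases apart by looking at the geometry of the fields.

The positive results \cite{Tr1,Ta,Sj2} rest on the symplectic geometry of the characteristic set. Most negative results come from spectral theory. Helffer \cite{He} observed that a singular solution can be built from a complex $\lambda$ for which an operator such as $-\Delta+(p(x)-\lambda)^2$ has a kernel. These non linear eigenvalues were found in dimension one by Pham The Lai--Robert \cite{PR} and Christ \cite{Ch1}. Chanillo, Helffer and Laptev \cite{CHL}, whose paper is our starting point, reached dimensions two and three through Lidskii's Theorem, and Helffer--Robert--Wang \cite{HRW} treated all even dimensions.

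Two general criteria have been put forward. Treves \cite{Tr2} conjectured that analytic hypoellipticity holds exactly when the Poisson strata of the characteristic set are symplectic. Albano, Bove and Mughetti \cite{ABM,BM} disproved the sufficiency of this condition and asked for a revised one. Christ \cite{Ch2} suggested that the regularity might be read off from the growth of a metric on phase space.

Behind both proposals lies the expectation that the answer does not change when the fields are replaced by other generators of the same module, or when a term of order zero is added. This is true of $C^\infty$ regularity and of the general Gevrey bound of Derridj--Zuily \cite{DZ}. Bove and Chinni \cite{BC} proved, under additional hypotheses, that analytic hypoellipticity survives lower order perturbations. A term of order zero does matter in Stein's example \cite{St}, but the operator there is not subelliptic.

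We show that the expectation is wrong. Let $(x_1,\dots,x_4,q,y,z)$ be the coordinates of $\R^7$, and write
$$
x_1+ix_2=re^{i\varphi},\qquad x_3+ix_4=se^{i\psi},\qquad E=r^2+s^4,\qquad t=r^2/E .
$$
Our operator is $P=\sum_{j=1}^{10}X_j^2$, where
\begin{equation}\label{fields}
\begin{aligned}
X_1&=\pa_{x_1}+x_2\pa_z, & X_2&=\pa_{x_2}-x_1\pa_z,\\
X_3&=\pa_{x_3}+x_4\pa_z, & X_4&=\pa_{x_4}-x_3\pa_z,\\
X_5&=\pa_q, & X_6&=\pa_y-q\pa_z,\\
X_7&=Ex_4\pa_z+r^2x_3\pa_y,\qquad & X_8&=(1+r^2)E^2\pa_z,\\
X_9&=x_1E^2\pa_y, & X_{10}&=x_2E^2\pa_y .
\end{aligned}
\end{equation}
The first six fields generate a Heisenberg algebra, so the bracket condition holds at step two. With dual variables $(\xi,\xi_q,\eta,\tau)$, the characteristic set is the symplectic manifold
\begin{equation}\label{char}
\Sigma=\{x=\xi=0,\ \xi_q=0,\ \eta=q\tau,\ \tau\neq0\}.
\end{equation}

We prove that \emph{$P$ is analytic hypoelliptic on $\R^7$} (Theorem \ref{yes}), and that \emph{$P+Q$ is not} (Theorem \ref{no}) when $Q$ is any one of
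\begin{equation}\label{pert}
\alpha x_1,\quad \alpha X_9,\quad \alpha X_9^2\quad(\alpha\in\R\setminus\{0\}),
\qquad \alpha e^{x_1}\quad(\alpha>0).
\end{equation}
Now $P+X_9$ is again a sum of ten squares, and it has the same principal symbol as $P$. The operator $P+3X_9^2$ is obtained by doubling one field, which leaves the Poisson strata unchanged and alters Christ's metric by a bounded factor. So no condition on the principal symbol, on the module of vector fields, or on the growth of that metric can be both necessary and sufficient for analytic hypoellipticity (Corollary \ref{cor}). Proposition \ref{zeroone} shows, for arbitrary H\"ormander sums of squares, that in a linear family of lower order perturbations analytic hypoellipticity holds either always or almost never.

The mechanism is as follows. Separation of variables leads to a quadratic pencil $T(\theta)$ in the variable $x$. Expand in Fourier series in $\varphi$ and $\psi$, with indices $m$ and $n$. The term $X_7^2$ moves $n$ by $\pm2$ at unequal rates, and the bias depends on $m$. Since $P$ commutes with rotations in $\varphi$, the index $m$ is conserved, and on each line $m=\mathrm{const}$ the bias can be removed by a conjugation. A perturbation which couples neighbouring values of $m$, however weakly, creates closed circuits. The bias accumulated along a suitable circuit then forces an eigenvalue.

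Several ingredients are borrowed. The contrast between a line and a circuit is that of the Hatano--Nelson model \cite{HN}. That a circle symmetry can suppress the spectrum of a non selfadjoint problem is known from Christiansen's potentials without resonances \cite{Cn}. The proof of regularity uses analytic dilations \cite{AC} and is in the spirit of Sj\"ostrand's deformations \cite{Sj2}. The passage from eigenvalues to singular solutions goes back to \cite{OR,Me}.

The fields \eqref{fields} are linearly dependent. We do not know whether the same phenomenon occurs for independent fields.

\section{The Krein--Rutman Theorem and a criterion}

Let $\mathcal H$ be the $L^2$ space of a $\sigma$-finite measure. An operator on $\mathcal H$ is \emph{positivity preserving} if it maps non negative functions to non negative functions. The role played by Lidskii's Theorem in \cite{CHL} will be played by the following result \cite{KR}.

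\begin{theorem}
If the spectral radius of a compact positivity preserving operator is not zero, then it is an eigenvalue.
\end{theorem}

\begin{corollary}[Positivity criterion]\label{crit}
Let $T(\theta)=A-N(\theta)$ for $0\le\theta\le\rho$. Suppose that $A>0$ is selfadjoint, that $A^{-1}$ is compact and positivity preserving, and that $N(\theta)$ is a norm continuous family of bounded positivity preserving operators. Assume that
\begin{enumerate}
\item $\langle T(0)\phi,\phi\rangle>0$ for every non zero $\phi\in D(A)$;
\item no $\phi\in D(A)$ satisfies $\phi\ge0$ and $T(\rho)\phi>0$ almost everywhere.
\end{enumerate}
Then $T(\theta)$ has a non trivial kernel for some $\theta\in\,]0,\rho]$.
\end{corollary}

\begin{proof}
The operator $K(\theta)=A^{-1}N(\theta)$ is compact and positivity preserving. Its spectral radius $\nu(\theta)$ is continuous, because the spectral radius is norm continuous on compact operators.

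If $\nu(0)\ge1$, an eigenvector gives $\langle T(0)\phi,\phi\rangle=(1-\nu(0))\langle A\phi,\phi\rangle\le0$, which is excluded. If $\nu(\rho)<1$, choose $f>0$ in $\mathcal H$. Then $\phi=\sum_{j\ge0}K(\rho)^jA^{-1}f$ is non negative and $T(\rho)\phi=f$, which is also excluded. Hence $\nu(\theta)=1$ for some $\theta\in\,]0,\rho]$, and a corresponding eigenvector lies in the kernel of $T(\theta)$.
\end{proof}

\section{The pencil associated with $P+Q$}\label{pencil}

Fix one of the perturbations \eqref{pert}. Let $\tau$ be large, and put
\begin{equation}
\rho=\tau^{-1/14},\qquad h=\tau^{-1/2}=\rho^7 .
\end{equation}
The constants $c,C>0$ below are independent of $\tau$. For $0\le\theta\le\rho$ we look for solutions of $(P+Q)u=0$ of the form
\begin{equation}\label{ansatz}
u=\exp\left(i\tau z+\theta\tau y-\tfrac12\tau q^2-i\theta\tau q\right)\phi(x).
\end{equation}
On such functions $X_5^2+X_6^2$ acts as $-\tau$, and $Q$ acts as multiplication by
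$$
b=\alpha x_1,\qquad \alpha\theta\tau E^2x_1,\qquad \alpha\theta^2\tau^2E^4x_1^2,\qquad \alpha e^{x_1}
$$
respectively. The equation becomes $T(\theta)\phi=0$, with
\begin{equation}\label{T}
T(\theta)=H+\tau+\tau^2E^4\big((1+r^2)^2-\theta^2r^2\big)+\tau^2(Ex_4-i\theta r^2x_3)^2-b .
\end{equation}
Here $H$ is the magnetic Laplacian obtained from $-\sum_{j\le4}X_j^2$ on replacing $\pa_z$ by $i\tau$. We realize it on $\Omega=\{r<1,\ s<1\}\subset\R^4$ with Dirichlet conditions.

\paragraph{The order structure.}
We write
$$
\phi=(rs)^{-1/2}\sum_{m,n\in\mathbb Z}u_{m,n}(r,s)\,e^{im\varphi+in\psi}.
$$
This identifies $L^2(\Omega)$ with $\mathcal H=L^2(\mathbb Z^2\times\,]0,1[^2)$. \emph{Positivity always refers to this identification}: $\phi\ge0$ means that $u_{m,n}\ge0$ for all $m,n$. On $u_{m,n}$ the operator $H$ acts as
\begin{equation}\label{H}
-\Delta+\Big(\frac mr-\tau r\Big)^2+\Big(\frac ns-\tau s\Big)^2-\frac1{4r^2}-\frac1{4s^2},
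\qquad \Delta=\pa_r^2+\pa_s^2 .
\end{equation}
Replacing each $u_{m,n}$ by $|u_{m,n}|$ preserves the form domain of $H$ and does not increase its quadratic form. By the Beurling--Deny criterion, the compact operator $(H+\Lambda)^{-1}$ is positivity preserving for every $\Lambda>0$.

\paragraph{The coupling terms.}
Expressing $x_3$ and $x_4$ through $e^{\pm i\psi}$, we find
\begin{equation}\label{hop}
\tau^2(Ex_4-i\theta r^2x_3)^2=J\,\big(2-\kappa e^{2i\psi}-\kappa^{-1}e^{-2i\psi}\big),
\end{equation}
where
$$
J=\tfrac14\tau^2s^2E^2(1-\theta^2t^2)\ge0,\qquad \kappa=\frac{1+\theta t}{1-\theta t}>0 .
$$
The operator $P$ is invariant under rotations in $\varphi$. If $\alpha<0$, we rotate by $\pi$ in the first two cases of \eqref{pert} and by $\pi/2$ in the third. After this we have, in all four cases,
\begin{equation}\label{b}
b=\sum_{l\in\mathbb Z} b_l(r,s)e^{il\varphi},\qquad b_l=b_{-l}\in\R,\qquad b_l\ge0\ \text{ for } l\ne0 .
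\end{equation}

Take $A=H+\Lambda$, with $\Lambda$ large depending on $\tau$. By \eqref{hop} and \eqref{b}, $N(\theta)=A-T(\theta)$ is multiplication by a bounded function all of whose Fourier coefficients are non negative. It is therefore positivity preserving. Moreover $T(0)\ge\tau-C>0$ in the sense of forms. Only the second assumption of Corollary \ref{crit} remains to be checked.

\section{The main estimates}\label{tools}

In this section $\theta=\rho$, and we suppose that some $\phi\in D(A)$ satisfies $\phi\ge0$ and $T(\rho)\phi>0$. We study how the size of $u_{m,n}$ varies with $m$ and $n$.

For $m,n>0$ the two squares in \eqref{H} vanish at the point
$$
p_{m,n}=\big(\sqrt{m/\tau},\sqrt{n/\tau}\,\big)
$$
of the $(r,s)$ plane. We work within distance $10h$ of the rectangle
$$
R=[\rho^2/2,\,9\rho^2]\times[\rho/2,\,3\rho].
$$
In this region
$$
E\asymp\rho^4,\qquad J\asymp\tau^2\rho^{10}=\tau\rho^{-4},\qquad \tau^2E^4+|b|\le C\tau,\qquad b_j\ge\tau^{-1},
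$$
where $j=2$ if $Q=\alpha X_9^2$ and $j=1$ otherwise. Within distance $10h$ of $p_{m,n}$ the two squares in \eqref{H} are at most $C\tau^2h^2=C\tau$. At points within $10h$ of both $R$ and $p_{m,n}$, the inequality $T(\rho)\phi>0$ therefore gives
\begin{equation}\label{super}
\begin{split}
(-\Delta+C\tau+2J)\,u_{m,n}>{}&J\big(\kappa\,u_{m,n-2}+\kappa^{-1}u_{m,n+2}\big)\\
&+\tau^{-1}\big(u_{m-j,n}+u_{m+j,n}\big).
\end{split}
\end{equation}
We have dropped the other terms coming from $b$, which are non negative. Note that $u_{m,n}\in H^2_{\rm loc}$.

For $p=(r_0,s_0)\in R$, let
$$
\chi_p=\cos\frac{\pi(r-r_0)}{2h}\,\cos\frac{\pi(s-s_0)}{2h}
$$
on the square of side $2h$ centred at $p$, and let $\chi_p=0$ elsewhere. Set
$$
U_{m,n}(p)=\int\chi_p\,u_{m,n}\,dr\,ds .
$$
For $u\ge0$, Green's formula gives $\int\chi_p(-\Delta u)\le\frac{\pi^2}2\tau\int\chi_pu$. On the square, $J/J(p)$ and $\kappa/\kappa(p)$ are $1+O(h/\rho^2)=1+O(\rho^5)$. We multiply \eqref{super} by $\chi_p/J(p)$ and integrate. Whenever $|p-p_{m,n}|\le2h$, the result is
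\begin{equation}\label{discrete}
\begin{split}
(2+C\rho^4)\,U_{m,n}(p)>{}&\kappa(p)\,U_{m,n-2}(p)+\kappa(p)^{-1}U_{m,n+2}(p)\\
&+\tau^{-3}\big(U_{m-j,n}(p)+U_{m+j,n}(p)\big).
\end{split}
\end{equation}
In particular $U_{m,n}(p)>0$, and we may define $S_{m,n}(p)=\log U_{m,n}(p)$.

\begin{lemma}\label{three}
Let $p,p'\in R$ be within distance $h$ of $p_{m,n}$. Then, uniformly,
\begin{align}
S_{m,n}(p')-S_{m,n}(p)&=O(\rho^{-4}),\label{A}\\
S_{m+2,n}(p)-S_{m,n}(p)&=O(\log\tau),\label{B}\\
S_{m,n+2}(p)-S_{m,n}(p)&=2\rho\,t(p)+O(\rho^2).\label{C}
\end{align}
\end{lemma}

\begin{proof}
Let $D$ be the disc of radius $4h$ centred at $p_{m,n}$. By \eqref{super}, we have $(-\Delta+M)u_{m,n}\ge0$ in $D$, with $M=C\tau\rho^{-4}$. The maximum principle for the heat equation gives
$$
u_{m,n}\ge e^{-Mh^2}e^{h^2\Delta_D}u_{m,n},
$$
where $\Delta_D$ is the Dirichlet Laplacian of $D$. By scaling, the kernel of $e^{h^2\Delta_D}$ is at least $ch^{-2}$ on the concentric disc of radius $3h$. This disc contains the supports of $\chi_p$ and $\chi_{p'}$. Hence $U_{m,n}(p')\ge ce^{-C\rho^{-4}}U_{m,n}(p)$, and \eqref{A} follows by symmetry.

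A change of $m$ or $n$ by one unit moves $p_{m,n}$ by $O(\rho^{12})$. So \eqref{discrete} holds, with the same $p$, for all pairs of indices within $\rho^{-3}$ of $(m,n)$. For such pairs it shows that a step of $\pm j$ in the first index multiplies $U$ by at most $3\tau^3$. This proves \eqref{B}.

For \eqref{C}, put $V_k=\kappa(p)^{-k}U_{m,n+2k}(p)$ and $\ell=\lceil\rho^{-2}\rceil$. By \eqref{discrete},
$$
V_{k-1}+V_{k+1}\le2V_k\cosh\delta\qquad(|k|\le \ell),
$$
where $\delta=C'\rho^2$ and $C'\ge1$. On $0\le k\le \ell+1$ we compare $V_{\pm k}$ with the exact solution $V_0\sinh((\ell+1-k)\delta)/\sinh((\ell+1)\delta)$. As $\ell\delta\ge1$, the discrete maximum principle yields
$$
V_{\pm1}\ge\frac{\sinh \ell\delta}{\sinh(\ell+1)\delta}\,V_0\ge e^{-2\delta}V_0 .
$$
It follows that also $V_1\le(2\cosh\delta-e^{-2\delta})V_0$. Thus $V_1/V_0=1+O(\rho^2)$. Since $\log\kappa=2\rho t+O(\rho^3)$, this is \eqref{C}.
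\end{proof}

\section{Application of the positivity criterion}

\begin{lemma}
For $\tau$ large, no $\phi\in D(A)$ satisfies $\phi\ge0$ and $T(\rho)\phi>0$.
\end{lemma}

\begin{proof}
Suppose that $\phi$ exists. Choose even integers $m_0,m_1,n_0,n_1$ within distance $1$ of $\tau\rho^4$, $64\tau\rho^4$, $\tau\rho^2$, $4\tau\rho^2$ respectively. We travel in steps of length $2$ around the circuit
$$
(m_0,n_0)\to(m_1,n_0)\to(m_1,n_1)\to(m_0,n_1)\to(m_0,n_0).
$$
The point $p_{m,n}$ then moves in steps of size $o(h)$, and stays within $o(h)$ of the boundary of $[\rho^2,8\rho^2]\times[\rho,2\rho]$. We start with $p=p_{m_0,n_0}$. We reset $p$ to the current $p_{m,n}$ each time $|p-p_{m,n}|$ exceeds $h/2$, and once more at the end. The increments of $S_{m,n}(p)$ add up to zero. They are of three kinds.

There are $O(\rho/h)=O(\rho^{-6})$ resets. By \eqref{A} they contribute $O(\rho^{-10})$.

There are $O(\tau\rho^4)=O(\rho^{-10})$ steps in $m$. By \eqref{B} they contribute $O(\rho^{-10}\log\tau)$.

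There are $(\frac32+o(1))\rho^{-12}$ upward steps in $n$, on the side $m=m_1$, and as many downward steps on the side $m=m_0$. Recall that $t=r^2/(r^2+s^4)$. On the first side $t(p)\ge\frac{64}{64+16}-o(1)$, and on the second $t(p)\le\frac12+o(1)$. By \eqref{C} these steps contribute at least
$$
2\rho\,\Big(\frac45-\frac12-o(1)\Big)\,\frac32\,\rho^{-12}=\Big(\frac9{10}-o(1)\Big)\rho^{-11}.
$$
Since $\rho\log\tau\to0$, the total is positive for large $\tau$. This is a contradiction.
\end{proof}

All the assumptions of Corollary \ref{crit} are now verified, and we have obtained the following result.

\begin{theorem}\label{eigen}
Let $Q$ be as in \eqref{pert}. For every large $\tau$ there exist $\theta\in\,]0,\tau^{-1/14}]$ and a non zero $\phi\in H_0^1(\Omega)$ such that $T(\theta)\phi=0$.
\end{theorem}

\section{The unperturbed operator}

When $Q=0$, estimate \eqref{B} is lost. We now show that there are then no eigenvalues near the real domain at all.

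Put $Y=(y,z)$ and $\omega=(\eta,\tau)$. Let $L(\omega)$ be the Friedrichs extension, on $L^2(\R^5_{x,q})$, of the Fourier transform of $-P$ with respect to $Y$. The fields $X_5$ and $X_6$ give $L(\omega)\ge|\tau|$. We use the Gaussians $e_\zeta$ of Appendix \ref{appA}, which depend on a parameter $\lambda\ge1$.

\begin{lemma}\label{holo}
Let $\omega_0=(\eta_0,\tau_0)\in\R^2$ with $\tau_0\ne0$. Let $q_0=\eta_0/\tau_0$, and let $\zeta_0\in T^*\R^5$ be the zero covector at $(x,q)=(0,q_0)$. There are $\delta_0,C>0$ with the following property. If $\lambda\ge1$ and $\zeta,\zeta'$ are within distance $\varepsilon\le1$ of $\zeta_0$, then
$$
F(\omega)=\langle L(\lambda\omega)^{-1}e_{\zeta'},e_\zeta\rangle
$$
extends holomorphically to the ball $|\omega-\omega_0|<\delta_0$ of $\mathbb C^2$, and
\begin{equation}\label{Fbound}
|F(\omega)|\le C\exp\big(C\lambda(\varepsilon^2+|\im\omega|^2)\big).
\end{equation}
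\end{lemma}

\begin{proof}
With $D=-i\pa$, the quadratic form of $L(\lambda\omega)$ is $\sum_{j=1}^9\|Z_ju\|^2$, where
\begin{gather*}
Z_1=D_r,\qquad Z_2=r^{-1}D_\varphi-\lambda\tau r,\qquad Z_3=D_s,\qquad Z_4=s^{-1}D_\psi-\lambda\tau s,\\
Z_5=D_q,\qquad Z_6=\lambda(\eta-\tau q),\qquad Z_7=\lambda(\tau Ex_4+\eta r^2x_3),\\
Z_8=\lambda\tau(1+r^2)E^2,\qquad Z_9=\lambda\eta rE^2 .
\end{gather*}
We write $Z_j^0$ for the value of $Z_j$ at $\omega_0$. Let $\mathcal D_m$ be the space of $u\in C_0^\infty(\R^5)$ with $D_\varphi u=mu$. These spaces are orthogonal for the form, and their span is a form core. On $\mathcal D_m$, $Z_2$ is a multiplication operator. All constants below are independent of $m$ and $\lambda$.

\medskip\noindent\emph{The conjugation.}
Put $\delta=|\omega-\omega_0|$ and $k=\tau_0/\tau$. For $0\le t\le1$ define
$$
\gamma(\omega,t)=\arctan\frac{\eta\,t}{\tau\,(t+k(1-t))},\qquad
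\beta(\omega,t)=\gamma(\omega,t)-\gamma(\omega_0,t).
$$
These functions are analytic in $t\in[0,1]$ and holomorphic in $\omega$ near $\omega_0$, and $|\beta|+|\pa_t\beta|\le C\delta$. In the quotient $t=r^2/(r^2+s^4)$ we now replace $r^2$ by a number which depends only on $m$. We set
$$
a=\max\Big(\frac m{\lambda\tau_0},0\Big),\qquad t_m(s)=\frac a{a+s^4},
$$
with $t_m=0$ if $a=0$, and then
$$
\beta_m(s)=\beta(\omega,t_m(s)),\qquad \Psi_m(s)=\int_0^sv^2\beta_m'(v)\,dv .
$$
Both $\beta_m$ and $\Psi_m$ are smooth functions of $s^2$. Since $st_m'=-4t_m(1-t_m)$,
\begin{equation}\label{beta}
|\beta_m|+|s\beta_m'|\le C\delta,\qquad|\Psi_m|\le C\delta s^2 .
\end{equation}
For real $\omega$ near $\omega_0$, define a bijection of $\mathcal D_m$ by
$$
W_\omega u=k\,e^{i\lambda\tau_0\Psi_m(s)}\,u\big(k^{1/2}r,\ \varphi,\ k^{1/2}s,\ \psi-\beta_m(s),\ q+\eta/\tau-q_0\big).
$$
Summing over $m$, we obtain a unitary operator $W_\omega$ on $L^2(\R^5)$.

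\medskip\noindent\emph{The conjugated form.}
On $\mathcal D_m$, the coefficients of $\tilde Z_j(\omega)=W_\omega Z_jW_\omega^{-1}$ extend holomorphically in $\omega$. We claim that for complex $\omega$ near $\omega_0$ and $u\in\mathcal D_m$,
\begin{equation}\label{close}
|\tilde Z_j(\omega)u-Z_j^0u|\le C\delta\sum_i|Z_i^0u| .
\end{equation}
A direct computation gives $\tilde Z_j=k^{-1/2}Z_j^0$ for $j=1,2,4$, and
$$
\tilde Z_3=k^{-1/2}\big(Z_3^0+s\beta_m'Z_4^0\big),\qquad \tilde Z_5=Z_5^0,\qquad \tilde Z_6=k^{-1}Z_6^0 .
$$
For $j=8,9$ we have $|\tilde Z_j-Z_j^0|\le C\delta|Z_8^0|$. There remains
$$
\tilde Z_7=\lambda Es\,B(\omega,t)\,\sin\big(\psi+\gamma(\omega_0,t)+\beta(\omega,t)-\beta(\omega,t_m)\big),
$$
where $t=r^2/E$, and where $B=k^{3/2}\tau(t+k(1-t))/\cos\gamma$ is analytic and does not vanish. Hence
$$
|\tilde Z_7-Z_7^0|\le C\delta\,\big(|Z_7^0|+\lambda Es\,|t-t_m|\big).
$$
Where $E\ge1$, we have $\lambda Es\le\lambda E^2\le C|Z_8^0|$. Where $E\le1$, we have $r,s\le1$ and
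$$
E\,|t-t_m|=\frac{s^4\,|r^2-a|}{a+s^4}\le\Big|r^2-\frac m{\lambda\tau_0}\Big|=\frac{r\,|Z_2^0|}{\lambda|\tau_0|}.
$$
This proves \eqref{close}.

Consider the forms $\sum_j\langle\tilde Z_j(\omega)u,\tilde Z_j(\bar\omega)u'\rangle$. By \eqref{close}, they differ from the form of $L(\lambda\omega_0)$ by a perturbation of relative size at most $\frac12$ when $\delta<\delta_0$, for some small $\delta_0$. Their closures make up a holomorphic family of sectorial forms with a fixed domain \cite[Chapter VII, \S4]{Ka}. The associated operators $\tilde L(\omega)$ have holomorphic inverses, of norm at most $2/(\lambda|\tau_0|)$. For real $\omega$ we have $\tilde L(\omega)=W_\omega L(\lambda\omega)W_\omega^{-1}$, and so
\begin{equation}\label{F}
F(\omega)=\langle\tilde L(\omega)^{-1}W_\omega e_{\zeta'},W_{\bar\omega}e_\zeta\rangle .
\end{equation}

\medskip\noindent\emph{The Gaussians.}
The function $e_\zeta$ is a product of three Gaussians, in $(x_1,x_2)$, in $(x_3,x_4)$ and in $q$. The operator $W_\omega$ acts on each factor separately, and only its action on the second depends on $m$. Each transformed factor is holomorphic in $\omega$.

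A complex rotation preserves $x_3^2+x_4^2$. By \eqref{beta}, and for small $\delta_0$, the three transformed factors are thus bounded respectively by
$$
Ce^{\lambda(C\varepsilon r-r^2/4)},\qquad Ce^{\lambda(C\varepsilon s-s^2/4)},\qquad
e^{C\lambda(\varepsilon^2+|\im\omega|^2)}e^{-\lambda(q-q_1)^2/2},
$$
for some real $q_1$. The second bound is uniform in $m$. Parseval's formula in $\varphi$ now shows that $W_\omega e_\zeta$ is holomorphic with values in $L^2$, with norm at most $C\exp(C\lambda(\varepsilon^2+|\im\omega|^2))$. The lemma follows from \eqref{F}.
\end{proof}

\begin{theorem}\label{yes}
The operator $P$ is analytic hypoelliptic on $\R^7$.
\end{theorem}

\begin{proof}
We use the facts (a), (b), (c) of Appendix \ref{appA}. Let $G$ be the bounded operator on $L^2(\R^7)$ given by the Fourier multiplier $-1_{\{|\tau|\ge1\}}L(\omega)^{-1}$. (The preceding proof shows that $L(\omega)^{-1}$ is strongly continuous for $\tau\neq0$.) Let $\Pi$ be given by the multiplier $1_{\{|\tau|<1\}}$. On test functions,
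\begin{equation}\label{inverse}
PG=GP=I-\Pi .
\end{equation}
The kernel of $\Pi$ is $\delta(x-x')\delta(q-q')\delta(y-y')$ times an entire function of $z-z'$. So at each point of $\WF'(\Pi)$ the two covectors are equal and have $\tau=0$.

Let $(\mu,\mu')\in\WF'(G)$. Since $G$ commutes with $\pa_y$ and $\pa_z$, (a) shows that $\mu$ and $\mu'$ have the same component $\omega=\omega_0$. Neither covector is zero. Otherwise the other one would have $\omega_0=0$ and be non characteristic, so that $(\mu,\mu')\in\WF'(I-\Pi)$ by (a) and \eqref{inverse}, which is impossible.

We claim that $\mu\in\Sigma$ implies $\mu'=\mu$. Suppose that $\mu\in\Sigma$ and $\mu'\ne\mu$. Then $\tau_0\ne0$ and $(\mu,\mu')\notin\WF'(I-\Pi)$, so $\mu'\in\Sigma$ by (a). In view of \eqref{char},
$$
\mu=(\zeta_0;Y_0,\omega_0),\qquad\mu'=(\zeta_0;Y_0',\omega_0),\qquad d=|Y_0-Y_0'|>0 .
$$
Let $\mu_1=(\zeta;Y_1,\omega_1)$ and $\mu_1'=(\zeta';Y_1',\omega_1')$ be within distance $\varepsilon\le d/4$ of $\mu$ and $\mu'$. By Plancherel's formula, $|\langle Ge_{\mu_1'},e_{\mu_1}\rangle|$ is a constant multiple of
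$$
\Big|\int_{|\lambda\tau|\ge1}\exp\lambda\Big(i\omega\cdot(Y_1-Y_1')-\tfrac12(\omega-\omega_1)^2-\tfrac12(\omega-\omega_1')^2\Big)F(\omega)\,d\omega\Big| ,
$$
and $F$ is uniformly bounded on the domain of integration.

Choose a smooth $\chi$ with $0\le\chi\le1$, supported in $|\omega-\omega_0|<\delta_0/2$ and equal to $1$ near $\omega_0$. For large $\lambda$, Lemma \ref{holo} and Stokes' formula allow us to move the contour to $\omega+i\varepsilon_1\chi(\omega)(Y_0-Y_0')/d$, with $0<\varepsilon_1<\delta_0/2$. By \eqref{Fbound}, the integrand is then at most
$$
C\exp\lambda\Big(-\tfrac12d\,\varepsilon_1\chi+C\varepsilon_1^2\chi^2+C\varepsilon^2-\tfrac12|\omega-\omega_1|^2-\tfrac12|\omega-\omega_1'|^2\Big).
$$
We fix $\varepsilon_1$ with $C\varepsilon_1\le d/4$, and then take $\varepsilon$ small. The integral is now $O(e^{-c\lambda})$, uniformly in $\mu_1,\mu_1'$. By (c), $(\mu,\mu')\notin\WF'(G)$. This contradiction proves the claim.

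Finally, let $Pu$ be analytic near some point. By H\"ormander's theorem $u$ is smooth there, and after a cutoff we may assume that $u\in C_0^\infty$. Then $u=GPu+\Pi u$. By (b) and the claim, $\WF(u)\cap\Sigma\subset\WF(Pu)$. Together with (a), this gives $\WF(u)\subset\WF(Pu)$.
\end{proof}

\section{Application to the instability of analytic hypoellipticity}

\begin{theorem}\label{no}
Let $Q$ be as in \eqref{pert}, and let $1\le\sigma<14/13$. The equation $(P+Q)u=0$ has a solution near the origin which is not of Gevrey class $\sigma$ in any neighbourhood of the origin. In particular, $P+Q$ is not analytic hypoelliptic, even in the sense of germs.
\end{theorem}

\begin{proof}
Take $\theta$ and $\phi$ from Theorem \ref{eigen}, with $\|\phi\|=1$. On $\Omega$ we have $|b|\le C(1+\theta^2\tau^2)$. The real part of $\langle T(\theta)\phi,\phi\rangle=0$ therefore gives
$$
\|E^2\phi\|^2\le C(\tau^{-2}+\theta^2)\longrightarrow0\qquad(\tau\to\infty).
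$$
So $\phi$ concentrates at $x=0$.

Let $u_\tau$ be the solution \eqref{ansatz} on $\mathcal U=\Omega\times\,]-1,1[^3$. For every neighbourhood $\mathcal U'\subset\mathcal U$ of the origin and for large $\tau$,
$$
\|u_\tau\|_{L^2(\mathcal U')}\ge c\,e^{-2\theta\tau}\|u_\tau\|_{L^2(\mathcal U)}.
$$
If the theorem were false, Lemma \ref{baire} applied to $u_\tau$ would give
$$
\tau^k\le C^{k+1}k^{\sigma k}\exp(2\tau^{13/14})\qquad(k\ge1).
$$
Let $k$ be the integer part of $(\tau/eC)^{1/\sigma}$. We get $e^k\le C\exp(2\tau^{13/14})$, which fails for large $\tau$ since $1/\sigma>13/14$.
\end{proof}

We make no claim that the exponent $14/13$ is optimal.

\begin{corollary}\label{cor}
Consider sums of squares of real analytic vector fields satisfying H\"ormander's condition. In this class, analytic hypoellipticity can be destroyed by each of the following operations:
\begin{enumerate}
\item multiplying one of the fields by a positive constant;
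\item transforming the fields by an analytic orthogonal matrix, which preserves the principal symbol;
\item adding an arbitrarily small constant to the operator.
\end{enumerate}
\end{corollary}

\begin{proof}
Replacing $X_9$ by $cX_9$, with $0<c\neq1$, turns $P$ into $P+(c^2-1)X_9^2$. This gives the first assertion.

If a pair of fields $(X,X')$ is replaced by $(\cos g\,X+\sin g\,X',\ -\sin g\,X+\cos g\,X')$, the sum of their squares increases by $(Xg)X'-(X'g)X$. With the pair $(X_5,X_9)$ and $g=\alpha q$, we obtain $P+\alpha X_9$. This gives the second.

For the third, note that $\sum_j(e^{-x_1/2}X_j)^2=e^{-x_1}(P-\frac12X_1)$. Rotating the pair $(e^{-x_1/2}X_5,e^{-x_1/2}X_1)$ by $g=q/2$ removes the first order term. Hence $P'=e^{-x_1}P$ is a sum of squares, and it is analytic hypoelliptic. But $P'+\alpha=e^{-x_1}(P+\alpha e^{x_1})$ is not, for any $\alpha>0$.
\end{proof}

In the families $P+\alpha x_1$ and $P+\alpha X_9$, exactly one operator is analytic hypoelliptic. The opposite situation, in which the property fails only for exceptional parameters, never occurs.

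\begin{proposition}\label{zeroone}
Let $V_1,\dots,V_N$ be real analytic vector fields satisfying H\"ormander's condition on an open set, and let $a_0,\dots,a_N$ be real valued analytic functions. The set $\mathcal S$ of those $\alpha\in\R$ for which
$$
P_\alpha=\sum V_j^2+\alpha\Big(a_0+\sum a_jV_j\Big)
$$
is analytic hypoelliptic is either $\R$ or a set of measure zero.
\end{proposition}

\begin{proof}
Suppose that $\mathcal S$ is not a null set, and let $\alpha_0\in\R$. Choose $M>|\alpha_0|$ so that $\mathcal S\cap[-M,M]$ is not a null set. Let $P_{\alpha_0}u$ be analytic near a point $o$. Then $u$ is smooth near $o$. Some $V_j$ does not vanish at $o$, so by the Cauchy--Kovalevskaya theorem we may assume that $P_{\alpha_0}u=0$ near $o$.

On a small ball centred at $o$, Poincar\'e's inequality along this $V_j$ makes the Dirichlet form of $-P_\alpha$ uniformly coercive for complex $|\alpha|<2M$. Cut $u$ off inside this ball, and let $u_\alpha$ solve the Dirichlet problem $P_\alpha u_\alpha=P_{\alpha_0}u$. Then $u_\alpha$ is bounded and holomorphic in $\alpha$ with values in $L^2$, and $u_{\alpha_0}=u$. For $\alpha\in\mathcal S\cap[-M,M]$, $u_\alpha$ is analytic near $o$.

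Let $\mathcal S_l$ be the closed set of $\alpha\in[-M,M]$ such that
$$
|\langle u_\alpha,e_{(X,\Xi)}\rangle|\le l\,e^{-\lambda/l}\qquad\text{for }\ |X-o|\le1/l,\ \ \tfrac12\le|\Xi|\le2,\ \ \lambda\ge1 .
$$
By fact (c) of Appendix \ref{appA}, these sets cover $\mathcal S\cap[-M,M]$. One of them has positive measure, hence positive capacity. The two constants theorem in the disc $|\alpha|<2M$ transfers the uniform exponential decay from this set to $\alpha_0$. So $u$ is analytic near $o$.
\end{proof}

\appendix
\section{Analytic wave front sets}\label{appA}

We denote the analytic wave front set by $\WF$. For an operator $G$, the set $\WF'(G)$ is the analytic wave front set of its kernel, with the sign of the second covector reversed. For $\zeta=(X_0,\Xi)\in T^*\R^d$ and $\lambda\ge1$, we put
$$
e_\zeta(X)=\exp\big(i\lambda\,\Xi\cdot X-\tfrac12\lambda(X-X_0)^2\big).
$$
We use three standard facts. The first two are in \cite[Sections 8.5 and 8.6]{Ho2}. For the third, see \cite[Section 6]{Sj1} and \cite[Section 9.6]{Ho2}.
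\begin{enumerate}
\item[(a)] If $A$ is a differential operator with analytic coefficients, then $\WF(u)\subset\WF(Au)\cup\operatorname{Char}A$. This applies to the kernel of an operator, with $A$ acting in one or both groups of variables.
\item[(b)] If neither covector vanishes at any point of $\WF'(G)$, then $\WF(Gf)\subset\WF'(G)\circ\WF(f)$ for all compactly supported $f$.
\item[(c)] Let $u$ be a tempered distribution. A non zero covector $\zeta_0$ lies outside $\WF(u)$ if and only if $\langle u,e_\zeta\rangle=O(e^{-c\lambda})$ for some $c>0$, uniformly for $\zeta$ near $\zeta_0$. For the kernel of $G$, the quantity to be estimated is $\langle Ge_{\zeta'},e_\zeta\rangle$.
\end{enumerate}

\section{An a priori inequality}

The following lemma is classical; compare \cite{OR,Me}.

\begin{lemma}\label{baire}
Let $A$ be a differential operator with smooth coefficients on a neighbourhood $\mathcal U$ of the origin. Suppose that every solution $u\in L^2(\mathcal U)$ of $Au=0$ is of Gevrey class $\sigma$ in some neighbourhood of the origin. Then there are a neighbourhood $\mathcal U'$ of the origin and a constant $C$ such that all these solutions satisfy
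$$
\|\pa_z^ku\|_{L^2(\mathcal U')}\le C^{k+1}k!^\sigma\|u\|_{L^2(\mathcal U)}\qquad(k\ge0).
$$
\end{lemma}

\begin{proof}
The solutions form a closed subspace of $L^2(\mathcal U)$. For large integers $l$, consider the solutions such that $\|\pa_z^ku\|\le l^{k+1}k!^\sigma$ for all $k$, the norm being taken on the ball of radius $1/l$. These sets are closed, convex and symmetric, and they cover the subspace. By Baire's theorem one of them contains a ball centred at $0$. The inequality follows by homogeneity.
\end{proof}

\end{document}
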